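\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hn}{{\mathbb H}^n}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\fS}{{\mathfrak S}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Lossless estimates in all dimensions]
{Lossless Strichartz and spectral projection estimates on convex cocompact hyperbolic manifolds of all dimensions}
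\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Strichartz estimates without loss of derivatives, including the endpoint, and sharp spectral projection estimates for arbitrarily narrow windows on every convex cocompact hyperbolic manifold. This extends to all dimensions the results of Huang, Sogge, Tao and Zhang for hyperbolic surfaces, with no hypothesis on the limit set. The main step is to show that every such manifold has an essential spectral gap. We obtain the gap from a fractal uncertainty principle which remains valid when the limit set contains circles.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to show that the lossless Strichartz and spectral projection estimates which Huang, Sogge, Tao and Zhang~\cite{HSTZ} proved on surfaces hold on convex cocompact hyperbolic manifolds of any dimension. What has been missing above dimension two is a high frequency resolvent bound, and we shall supply one.

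Throughout, $M=\Gamma\backslash\Hn$, $n\ge2$, is a noncompact convex cocompact hyperbolic manifold. Thus $\Gamma$ is a nontrivial torsion-free discrete group of orientation preserving isometries, its limit set $\Lambda$ is not the whole sphere, and $\Gamma$ acts cocompactly on the convex hull of $\Lambda$. We put $d=n-1$ and $P=\sqrt{-\Delta}$, and we let $\Pi$ be the projection onto the orthogonal complement of the $L^2$ eigenfunctions. The resolvent
$$R(\la)=(-\Delta-d^2/4-\la^2)^{-1},\qquad \Im\la>0,$$
continues meromorphically to the complex plane, and its poles are the resonances.

We begin with the Schr\"odinger equation.

\begin{theorem}\label{thm1}
Let $M$ be a convex cocompact hyperbolic manifold of dimension $n\ge 2$, and let
\begin{equation}\label{adm}
2\le p<\infty,\qquad 2<q<\infty,\qquad \tfrac2p+\tfrac nq\ge\tfrac n2 .
\end{equation}
Then
\begin{equation}\label{loc}
\|e^{-it\Delta}u_0\|_{L^p_tL^q_x(M\times[0,1])}\le C\|u_0\|_{L^2(M)}.
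\end{equation}
If $\la=0$ is not a resonance, then in addition
\begin{equation}\label{glob}
\|e^{-it\Delta}\Pi u_0\|_{L^p_tL^q_x(M\times\R)}\le C\|u_0\|_{L^2(M)},
\end{equation}
and, for every $q\in(2,\infty]$,
\begin{equation}\label{disp}
\|e^{-it\Delta}\Pi\|_{L^{q'}(M)\to L^q(M)}\le C_q|t|^{-3/2},\qquad |t|\ge1.
\end{equation}
\end{theorem}

When $n\ge3$ the range \eqref{adm} contains the endpoint $(2,\frac{2n}{n-2})$. Estimates of this kind on $\Hn$ are due to Anker and Pierfelice~\cite{AP} and Ionescu and Staffilani~\cite{IS}, and Chen~\cite{Chen} treated nontrapping asymptotically hyperbolic manifolds. Burq, Guillarmou and Hassell~\cite{BGH} handled the quotients satisfying the pressure condition $\delta_\Gamma<d/2$, where $\delta_\Gamma$ is the dimension of $\Lambda$. For surfaces this condition was removed by J.~Wang~\cite{JWang} at the cost of $\e$ derivatives, and then in \cite{HSTZ} at no cost: there \eqref{loc} and \eqref{glob} are proved for $n=2$ and $\frac1p+\frac1q=\frac12$. Since then W.~Wang~\cite{WWang} has removed an evenness assumption from the resolvent estimate for asymptotically hyperbolic surfaces, and Zhang~\cite{Zhang} has considered asymptotically conic ends.

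We turn next to spectral projections. Recall the exponent of Sogge~\cite{Sogge},
$$\mu(q)=\max\bigl\{n(\tfrac12-\tfrac1q)-\tfrac12,\ \tfrac{n-1}2(\tfrac12-\tfrac1q)\bigr\}.$$

\begin{theorem}\label{thm2}
Let $M$ be a convex cocompact hyperbolic manifold of dimension $n\ge2$ and let $q\in(2,\infty]$. Then, for $\la\gg1$ and all $\delta\in(0,1]$,
\begin{equation}\label{proj}
\|\one_{[\la,\la+\delta]}(P)f\|_{L^q(M)}\le C_q\,\la^{\mu(q)}\delta^{1/2}\|f\|_{L^2(M)}.
\end{equation}
\end{theorem}

This is best possible, since summing over windows gives the unit band estimate, which is sharp. Passing to the $TT^*$ form, dividing by $\delta$ and letting $\delta\to0$, we get a restriction theorem.

\begin{corollary}\label{cor}
For $q\in(2,\infty]$ and $\la\gg1$ the spectral measure of $P$ satisfies
$$\|dE_P(\la)\|_{L^{q'}(M)\to L^q(M)}\le C_q\,\la^{2\mu(q)}.$$
\end{corollary}

Chen and Hassell~\cite{CH} proved this bound in the absence of trapping, and Han~\cite{Han} proved it when $\delta_\Gamma<d/2$. For $n=2$, Theorem~\ref{thm2} and Corollary~\ref{cor} are in \cite{HSTZ}, which removed a $\la^\e$ loss from the estimates of Anker, Germain and L\'eger~\cite{AGL}. The theorems of \cite{HSTZ} also cover surfaces of variable negative curvature. Our arguments use constant curvature, and we make no claim about variable curvature.

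Both theorems rest on the following one.

\begin{theorem}\label{gap}
For every convex cocompact hyperbolic manifold there is a $\beta>0$ such that only finitely many resonances lie in $\{\Im\la\ge-\beta\}$. Moreover, for $\e>0$ and $\chi\in C_0^\infty(M)$,
\begin{equation}\label{res}
\|\chi R(\la)\chi\|_{L^2\to L^2}\le C_{\e,\chi}|\la|^{-1+2\max(0,-\Im\la)+\e},\qquad |\la|\ge C_\e,\quad -\beta\le\Im\la\le1.
\end{equation}
\end{theorem}

This confirms, for hyperbolic manifolds, Zworski's conjecture~\cite{Zw} that hyperbolic trapping produces a gap. For $n=2$ it is the theorem of Bourgain and Dyatlov~\cite{BD}, which Tao~\cite{Tao} extended to variable curvature. In higher dimensions the classical gap requires $\delta_\Gamma<d/2$, and Backus, Leng and Tao~\cite{BLT} improved on it for Zariski dense groups. Cohen's uncertainty principle~\cite{Cohen} places no restriction on $\delta_\Gamma$ but needs porosity on lines; Jin, Zhang and Zhang~\cite{JZZ} used it to give an explicit gap for quasi-Fuchsian three-manifolds. A limit set containing a circle is not porous on lines, and the recent gap of Cunningham~\cite{Cun} for complex hyperbolic quotients likewise excludes complex circles. If $n\ge3$ and the convex core of $M$ has totally geodesic boundary, for instance, then both line porosity and the pressure condition fail.

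By the work of Dyatlov and Zahl~\cite{DZ}, Theorem~\ref{gap} follows from a fractal uncertainty principle. We use the upper half-space model with $\infty\notin\Lambda$, so that $\Lambda$ is a compact subset of $\R^d$, and we write $X(r)$ for the closed $r$-neighborhood of $X\subset\R^d$. Given $\chi\in C_0^\infty(\R^d\times\R^d)$ supported off the diagonal, let
$$\cB_hf(x)=h^{-d/2}\int_{\R^d}|x-y|^{2i/h}\chi(x,y)f(y)\,dy .$$

\begin{theorem}\label{fup}
There are $\rho\in(0,1)$ and $\beta_0>0$, depending only on $\Gamma$, such that for every $\chi$ as above
\begin{equation}\label{fupe}
\|\one_{\Lambda(h^\rho)}\,\cB_h\,\one_{\Lambda(h^\rho)}\|_{L^2(\R^d)\to L^2(\R^d)}\le C_\chi h^{\beta_0},\qquad 0<h<1.
\end{equation}
\end{theorem}

Theorem~3 of \cite{DZ} says that the analog of \eqref{fupe} on $\mathbb S^d$, with the chordal distance, implies Theorem~\ref{gap} for every $\beta<\beta_0$. Stereographic projection changes the kernel only by a smooth amplitude and by unimodular functions of $x$ and of $y$. So that analog follows from \eqref{fupe} after a slight increase of $\rho$, and Theorem~\ref{fup} implies Theorem~\ref{gap}.

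Let us outline the proofs. The circles in $\Lambda$ are the obstacle to \eqref{fupe}, and by a theorem of Lee and Oh~\cite{LO} they lie on a locally finite family of round spheres. (Unipotent dynamics was combined earlier with uncertainty principles, on compact quotients, in \cite{ADM} and \cite{KM}.) At a given point and scale, either $\Lambda$ has a hole on every line through the point, or a much larger sphere passes nearby. In the first case we use a unique continuation estimate which needs holes at only half of the scales. It comes from a Holmgren type theorem and compactness, rather than from the Beurling--Malliavin type multipliers of \cite{BD} and \cite{Cohen}, and so our $\beta$ is not explicit. In the second case we go back to the scale of the sphere, where its curvature gives a power gain through a weighted Fourier restriction estimate. An induction on scales combines the two gains. Finitely many large spheres remain, and for them we use the particular phase of $\cB_h$.

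The passage from the gap to Theorems~\ref{thm1} and~\ref{thm2} uses the logarithmic scale estimates of \cite{HSTZ}, which hold in all dimensions. The idea of working on logarithmic time intervals goes back to \cite{BGH}. Where those papers glue the intervals by local smoothing, we show that the wave kernel decays exponentially, uniformly on $M\times M$, so that times beyond a large multiple of $\log\la$ are negligible. No background manifold is needed, and neither is the Christ--Kiselev lemma, which is why $p=2$ is allowed.

In \S2 we deduce Theorems~\ref{thm1} and~\ref{thm2} from Theorem~\ref{gap}. Theorem~\ref{fup} is proved in \S3, apart from the unique continuation estimate, which occupies \S4. The notation $A\lesssim B$ means that $A\le CB$, where $C$ may depend on $M$, on the exponents and on fixed cutoffs, and $\|\cdot\|_{p\to q}$ is the $L^p\to L^q$ operator norm.

\section{Proofs of the lossless estimates}

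In this section we assume Theorem~\ref{gap}. Since $M$ has bounded geometry and curvature $-1$, Theorems~1.4 and~1.6 of \cite{HSTZ} apply to it. They state that, for $\varphi\in C_0^\infty((1/2,2))$ and $\la\gg1$,
\begin{equation}\label{logst}
\|e^{-it\Delta}\varphi(P/\la)f\|_{L^p_tL^q_x(M\times[0,\la^{-1}\log\la])}\lesssim\|f\|_2
\end{equation}
if \eqref{adm} holds with $\frac2p+\frac nq=\frac n2$, and that
\begin{equation}\label{logsp}
\|\one_{[\la,\la+(\log\la)^{-1}]}(P)\|_{2\to q}\lesssim\la^{\mu(q)}(\log\la)^{-1/2},\qquad 2<q\le\infty.
\end{equation}
We also need the Littlewood--Paley inequality of \cite[Lemma 4.1]{HSTZ}. If $\sum_{k\in\Z}\varphi(2^{-k}s)=1$ for $s>0$, $\varphi_k=\varphi(2^{-k}\,\cdot\,)$ for $k\ge1$ and $\varphi_0=1-\sum_{k\ge1}\varphi_k$, then
\begin{equation}\label{LP}
\|u\|_q\lesssim\Bigl(\sum_{k\ge0}\|\varphi_k(P)u\|_q^2\Bigr)^{1/2}+\|u\|_2,\qquad 2\le q<\infty.
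\end{equation}

Let $D=(-\Delta-d^2/4)^{1/2}$ on the range of $\Pi$. Functions of $D$ will be understood to vanish on the $L^2$ eigenfunctions. The resolvent has no nonzero real poles and at most a simple pole at $0$ (see \cite{MM}, \cite{Maz}, \cite{GZ}). For even $F\in\mathcal S(\R)$, Stone's formula therefore reads
\begin{equation}\label{stone}
F(D)=\frac1{\pi i}\int_\R F(\la)\,\la R(\la)\,d\la,
\end{equation}
when both sides are tested against functions in $C_0^\infty(M)$. We shall use the gap through the following consequence.

\begin{proposition}\label{mult}
Let $2<q\le\infty$. There are $c_q>0$ and $N\in\mathbb N$ such that for all even $F\in\mathcal S(\R)$
$$\|F(D)\|_{q'\to q}\lesssim[F]_q:=\max_{k\le N}\,\sup_{\tau\in\R}\,e^{-c_q|\tau|}\,|\hat F^{(k)}(\tau)|.$$
\end{proposition}

Its proof is given in \S2.3, after the two applications.

\subsection{Lossless Strichartz estimates}

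We shall pass from short time intervals to the whole line twice, both times by means of the next lemma.

\begin{lemma}\label{glue}
Let $2\le p<\infty$, $0<\ell\le1$, $A\ge1$, and let $U(t)=e^{-it\Delta}a(P)$ with $a$ bounded. Suppose that $\|U(t)f\|_{L^p_tL^q_x(M\times[0,\ell])}\le C_0\|f\|_2$ and that
$$\|U(t)U(s)^*\|_{q'\to q}\le C_0\,(|t-s|/\ell)^{-3/2}\quad\text{if }\,|t-s|\ge A\ell.$$
Then $\|U(t)f\|_{L^p_tL^q_x(M\times\R)}\le C\|f\|_2$, with $C$ depending only on $A$ and $C_0$.
\end{lemma}

\begin{proof}
Let $T_jf=\one_{[j\ell,(j+1)\ell)}(t)\,U(t)f$. By the first hypothesis and unitarity, each $T_jT_k^*$ has norm at most $C_0^2$ from $L^{p'}_tL^{q'}_x$ to $L^p_tL^q_x$. By the second one and H\"older's inequality, the norm is $O(\ell^{2/p}|j-k|^{-3/2})$ when $|j-k|\ge A+1$. These bounds are summable in $j-k$ and $p'\le p$. Young's inequality for sequences then shows that $\sum_{j,k}T_jT_k^*$ is bounded.
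\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We first claim that for $\varphi\in C_0^\infty((1/2,2))$ and $2<q\le\infty$ there is an $A\ge1$ with
\begin{equation}\label{hi}
\|e^{-it\Delta}\varphi(P/\la)\|_{q'\to q}\lesssim(\la|t|)^{-2},\qquad |t|\ge A\la^{-1}\log\la,\quad\la\gg1.
\end{equation}
Up to a unimodular constant this operator is $F(D)$ with $F(s)=e^{its^2}a_\la(s/\la)$, where the $a_\la$ are even, supported in $\{1/4\le|s|\le2\}$ and bounded in $C^\infty$. We have
$$\hat F^{(k)}(\tau)=\la^{k+1}\int(-is)^k e^{i(t\la^2s^2-\tau\la s)}a_\la(s)\,ds .$$
This is always $O(\la^{k+1})$, and integration by parts shows that it is $O(\la^{k+1}(\la^2|t|)^{-N-2})$ when $|\tau|\le\la|t|/4$. Hence
$$[F]_q\lesssim\la^{N+1}\bigl((\la^2|t|)^{-N-2}+e^{-c_q\la|t|/4}\bigr),$$
and \eqref{hi} follows from Proposition~\ref{mult} if $A$ is large.

Suppose that $\frac2p+\frac nq=\frac n2$. By \eqref{logst}, and \eqref{hi} with $|\varphi|^2$ in place of $\varphi$, Lemma~\ref{glue} applies with $\ell=\la^{-1}\log\la$. It gives
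$$\|e^{-it\Delta}\varphi(P/\la)f\|_{L^p_tL^q_x(M\times\R)}\lesssim\|\one_{[\la/2,2\la]}(P)f\|_2,\qquad\la\gg1.$$
On the time interval $[0,1]$, the finitely many remaining dyadic pieces are controlled by Sobolev embedding. Since $p\ge2$, we obtain \eqref{loc} from \eqref{LP}, Minkowski's inequality and orthogonality. The other pairs in \eqref{adm} come from these by lowering $p$, so for them \eqref{loc} follows from H\"older's inequality in $t$.

Now assume that $0$ is not a resonance. We can sum \eqref{hi} over large dyadic $\la$ when $|t|\ge1$. To prove \eqref{disp} it remains to estimate $F(D)$ for $F(s)=e^{its^2}a(s)$, with $a\in C_0^\infty(\R)$ even. By stationary phase there is a number $m_t$, independent of $\tau$, such that
$$\partial_\tau^k(\hat F(\tau)-m_t)=O\bigl(|t|^{-3/2}(1+|\tau|)^4\bigr),\qquad k\le N.$$
Fix an even $G\in C_0^\infty(\R)$ with integral one and let $G_\e=\e^{-1}G(\,\cdot\,/\e)$. Since $\hat G_\e(\tau)=\hat G(\e\tau)$, we have $\limsup_{\e\to0}[F-m_tG_\e]_q\lesssim|t|^{-3/2}$. On the other hand $\la R(\la)$ vanishes at $0$, so by \eqref{stone} $\langle G_\e(D)f_1,f_2\rangle\to0$ for $f_1,f_2\in C_0^\infty(M)$. Proposition~\ref{mult} thus yields $\|F(D)\|_{q'\to q}\lesssim|t|^{-3/2}$, which proves \eqref{disp}. Finally, \eqref{glob} follows from \eqref{loc}, \eqref{disp} and Lemma~\ref{glue} with $\ell=1$.
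\end{proof}

\subsection{Lossless spectral projection estimates}

\begin{proof}[Proof of Theorem~\ref{thm2}]
At high frequency, spectral windows for $P$ correspond to windows of comparable length and position for $D$, so we may work with $D$. Let $T=A\log\la$, where $A=2+N/c_q$. By \eqref{logsp},
\begin{equation}\label{win}
\|\one_I(D)\|_{q'\to q}=\|\one_I(D)\|^2_{2\to q}\lesssim\la^{2\mu(q)}T^{-1}
\end{equation}
for intervals $I\subset[\la/2,2\la]$ of length at most $1/T$. If $\delta\ge1/T$ we get \eqref{proj} by adding $O(\delta T)$ of these bounds.

Let $\delta<1/T$. Fix an even $\psi\in\mathcal S(\R)$ with $\psi\ge\one_{[-1,1]}$ and an even $\zeta\in C_0^\infty(\R)$ equal to one on $[-1,1]$. Put
$$F(s)=\psi((s-\la)/\delta)+\psi((s+\la)/\delta),\qquad\text{so that}\quad\hat F(\tau)=2\delta\hat\psi(\delta\tau)\cos\la\tau .$$
Since $\|\one_{[\la,\la+\delta]}(D)f\|_2^2\le\langle F(D)f,f\rangle$, it is enough to show that $\|F(D)\|_{q'\to q}\lesssim\delta\la^{2\mu(q)}$.

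Write $F=F_1+F_2$ with $\hat F_1(\tau)=\zeta(\tau/T)\hat F(\tau)$. Then $[F_2]_q\lesssim\delta\la^Ne^{-c_qT}\le\delta$, and Proposition~\ref{mult} disposes of $F_2$. Because $\delta T<1$, we have for every $L$
$$|F_1(s)|\le C_L\,\delta T(1+T|s-\la|)^{-L},\qquad s\ge0.$$
Divide $[0,\infty)$ into intervals $I$ of length $1/T$. Then
$$\|F_1(D)\|_{q'\to q}\le\sum_I\sup_I|F_1|\cdot\|\one_I(D)\|^2_{2\to q}.$$
By \eqref{win}, the intervals inside $[\la/2,2\la]$ contribute $O(\delta\la^{2\mu(q)})$. If $L$ is large the others contribute $O(\delta)$, by the Sobolev bound $\|\one_{[0,s]}(D)\|_{2\to q}\lesssim(1+s)^n$.
\end{proof}

\subsection{Kernel estimates}

We now prove Proposition~\ref{mult}. We shall use the following standard facts (see \cite{MM}, \cite{Maz}, \cite{GZ}). The manifold $M$ is the interior of a compact manifold $\overline M$ with boundary $\Sigma$. There is a smooth function $r\ge0$ on $M$, differing from the distance to the convex core by $O(1)$, such that $e^{-r}$ defines the boundary and the metric near infinity is $dr^2+e^{2r}g_\Sigma(e^{-r})$. Here $g_\Sigma(x)$ is a family of metrics on $\Sigma$ which is smooth up to $x=0$. The kernel of $R(\la)$ is symmetric, and $R(\la)$ maps $C_0^\infty(M)$ into $e^{(i\la-d/2)r}C^\infty(\overline M)$. There are finitely many $L^2$ eigenvalues $d^2/4-\kappa_l^2$, with $0<\kappa_l<d/2$, and the orthonormal eigenfunctions $e_l$ are $O(e^{-(d/2+\kappa_l)r})$.

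By Theorem~\ref{gap} we can fix $\beta\in(0,1/10)$ so that $\la R(\la)$ is holomorphic near the strip $|\Im\la|\le\beta$, and so that $\|\chi R(\la)\chi\|_{2\to2}\le C_\chi$ in this strip when $|\la|\ge\beta$. We first replace the cutoffs by exponential weights. The multiplier that we use is modeled on the $r^p$ method of Dafermos and Rodnianski~\cite{DR}.

\begin{lemma}\label{weight}
If $|\Im\la|=\beta$, then $\|e^{-3\beta r/2}R(\la)e^{-3\beta r/2}\|_{2\to2}\lesssim|\la|^2$.
\end{lemma}

\begin{proof}
For $\Im\la=\beta$ this follows from the spectral theorem, so let $\Im\la=-\beta$. We claim that there is an $r_0$, independent of $\la$, such that
\begin{equation}\label{end}
\|e^{-3\beta r/2}u\|_2\lesssim\|e^{3\beta r/2}f\|_2
\end{equation}
whenever $u\in e^{(i\la-d/2)r}C^\infty(\overline M)$ is supported in $\{r>r_0\}$ and $f=(-\Delta-d^2/4-\la^2)u$ has compact support.

Write the volume form as $\varrho\,dr\,dy$, with $dy$ a fixed density on $\Sigma$, and let $w=e^{-i\la r}\varrho^{1/2}u$ and $\tilde f=e^{-i\la r}\varrho^{1/2}f$. Then $w\in C^\infty(\overline M)$ and
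$$-w''-2i\la w'+A(r)w+Vw=\tilde f .$$
Here primes are $r$-derivatives, $V=O(e^{-r})$, and $A(r)\ge0$ is the operator on $L^2(\Sigma,dy)$ with quadratic form $e^{-2r}\int|d_yw|^2_{g_\Sigma(e^{-r})}\,dy$. For large $r$ we have $-A'\ge A$.

Let $a=5\beta$ and $\|v\|_a^2=\int_{r_0}^\infty e^{ar}\|v(r)\|^2_{L^2(\Sigma)}\,dr$. Pair the equation with $2e^{ar}w'$, take real parts and integrate by parts in $r$. There are no boundary terms, since $\|w'\|^2$ and $\langle Aw,w\rangle$ are $O(e^{-2r})$. We find that
$$(a-4\beta)\|w'\|_a^2+\int e^{ar}\langle(-A'-aA)w,w\rangle\,dr=2\Re\int e^{ar}\langle\tilde f-Vw,w'\rangle\,dr .$$
The second term is nonnegative, so $\beta\|w'\|_a\le2\|\tilde f\|_a+2\|Vw\|_a$. As $w(r_0)=0$, the Cauchy--Schwarz inequality gives $\sup_r\|w(r)\|\le a^{-1/2}e^{-ar_0/2}\|w'\|_a$. Hence $\|Vw\|_a\le Ce^{-r_0}\|w'\|_a$, which can be absorbed if $r_0$ is large. Since $|e^{i\la r}|=e^{\beta r}$, we conclude that
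$$\|e^{-3\beta r/2}u\|_2\lesssim\sup_r\|w(r)\|\lesssim\|\tilde f\|_a=\|e^{3\beta r/2}f\|_2 ,$$
which is \eqref{end}.

Now let $\chi_0,\chi\in C_0^\infty(M)$, with $\chi_0=1$ on $\{r\le r_0+1\}$ and $\chi=1$ near $\supp\chi_0$. For $f\in C_0^\infty(M)$ we apply \eqref{end} to $(1-\chi_0)R(\la)f$, and we bound $[\Delta,\chi_0]R(\la)f$ by the interior energy estimate. This gives
\begin{equation}\label{end2}
\|e^{-3\beta r/2}R(\la)f\|_2\lesssim\|e^{3\beta r/2}f\|_2+|\la|\,\|\chi R(\la)f\|_2 .
\end{equation}
Replacing $f$ by $\chi f$, we get $\|e^{-3\beta r/2}R(\la)\chi\|_{2\to2}\lesssim|\la|$. The transpose $\chi R(\la)e^{-3\beta r/2}$ obeys the same bound, and inserting this in \eqref{end2} finishes the proof.
\end{proof}

\begin{lemma}\label{ker}
There are $c>0$ and $N$ such that, if $j\ge0$, $g\in C_0^\infty((j-1,j+1))$ and $F(s)=\int g(\tau)\cos s\tau\,d\tau$, then $\|F(D)\|_{1\to\infty}\lesssim e^{-cj}\|g\|_{C^N}$.
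\end{lemma}

\begin{proof}
Take $N$ large, normalize $\|g\|_{C^N}=1$, and let $K(x,y)$ be the kernel of $F(D)$. We have $F(\la)=\frac12(G(\la)+G(-\la))$, where $G(\la)=\int g(\tau)e^{i\la\tau}d\tau$ satisfies
\begin{equation}\label{G}
|G(\la)|\lesssim(1+|\la|)^{-N}e^{-j\Im\la},\qquad0\le\Im\la\le d/2 .
\end{equation}

\noindent(i) $r(x)+r(y)\le3j/5$.

By \eqref{stone}, $F(D)=(2\pi i)^{-1}\int G(\la)\,\la\,(R(\la)-R(-\la))\,d\la$. The cutoff resolvent bounds allow us to move the contour to $\Im\la=\beta$. Applying $\Delta^k$ only inserts a polynomial in $\la$. So, if $B_x$ and $B_y$ are the unit balls about $x$ and $y$, Lemma~\ref{weight} and \eqref{G} give
$$\|\one_{B_x}\Delta^kF(D)\one_{B_y}\|_{2\to2}\lesssim e^{\frac32\beta(r(x)+r(y))-\beta j}\le e^{-\beta j/10},\qquad0\le k\le2n.$$
A local parametrix writes the point mass at $x$ as $\Delta^n\phi_1+\phi_0$, with $\phi_0,\phi_1$ supported in $B_x$. Since $M$ has bounded geometry, their $L^2$ norms are bounded uniformly in $x$. Doing the same at $y$, we obtain $|K(x,y)|\lesssim e^{-\beta j/10}$.

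\smallskip
\noindent(ii) $r(x)+r(y)\ge3j/5$.

Lift $x$ and $y$ to $\Hn$. The method of images for the shifted wave equation gives
\begin{equation}\label{images}
K(x,y)=\sum_{\gamma\in\Gamma}k(\dist(x,\gamma y))-\sum_lF(i\kappa_l)e_l(x)\overline{e_l(y)},
\end{equation}
where $k$ is the radial kernel of the corresponding operator on $\Hn$. It vanishes at distances greater than $j+1$. Each term of the second sum is $O(e^{\kappa_lj-\frac35(d/2+\kappa_l)j})=O(e^{-dj/10})$.

By spherical inversion \cite[Chapter IV]{Hel}, $k$ is a constant times $\int_\R G(\la)\phi_\la\,|{\bf c}(\la)|^{-2}d\la$. The spherical functions $\phi_\la$ are bounded by one for $|\Im\la|\le d/2$. The Plancherel density $|{\bf c}(\la)|^{-2}$ is a multiple of $\Gamma(\frac d2+i\la)\Gamma(\frac d2-i\la)/(\Gamma(i\la)\Gamma(-i\la))$, which is holomorphic and polynomially bounded for $|\Im\la|\le9d/20$. Moving the contour to $\Im\la=9d/20$, we get $|k|\lesssim e^{-9dj/20}$.

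It remains to count the terms. Let $x'$ and $y'$ be the points of the convex hull of $\Lambda$ nearest to $x$ and $y$. If $\dist(x',\gamma y')\ge1$, then convexity and hyperbolic trigonometry give
$$\dist(x,\gamma y)\ge r(x)+\dist(x',\gamma y')+r(y)-C.$$
The orbit of $y'$ is uniformly separated, and balls of radius $s$ have volume $O(e^{ds})$. So the first sum in \eqref{images} has $O(e^{2dj/5})$ nonzero terms, and it is $O(e^{-dj/20})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mult}]
Take an even $\zeta\in C_0^\infty((-1,1))$ with $\sum_j\zeta(\tau-j)=1$. Then $F=\sum_{j\in\Z}F_j$, where $F_j(s)=(2\pi)^{-1}\int\zeta(\tau-j)\hat F(\tau)\cos s\tau\,d\tau$, and $F_{-j}=F_j$. Interpolating between Lemma~\ref{ker} and the trivial $L^2$ bound yields
$$\|F_j(D)\|_{q'\to q}\lesssim e^{-c(1-2/q)|j|}\,\|\hat F\|_{C^N([j-1,j+1])}.$$
We take $c_q=\frac c2(1-\frac2q)$ and sum over $j$.
\end{proof}

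\section{Fractal uncertainty for limit sets}

This section contains the proof of Theorem~\ref{fup}. The case $d=1$ is in \cite{BD}, so we assume that $d\ge2$.

By a \emph{copy} of $\Lambda$ we mean its image under a similarity of $\R^d$. The limit set is Ahlfors regular of dimension $\delta_\Gamma<d$ (see \cite{Sul}). Consequently there are $\nu_0>0$ and $\alpha\in(d-\frac12,d)$ such that, for every copy $Y$ and every ball $B$ of radius $t>0$,
\begin{equation}\label{por}
B\setminus Y\ \text{contains a ball of radius }\nu_0t,\qquad\text{and}\qquad|Y(1)\cap B|\lesssim t^\alpha .
\end{equation}

\subsection{Spheres in the limit set}

A \emph{sphere} will be a round sphere of any dimension from $1$ to $d-1$, and $\rad S$ will denote its radius. Let $\fS$ be the family of maximal spheres contained in $\Lambda$. It is $\Gamma$-invariant and may be empty. Every circle in $\Lambda$ lies on one of its members.

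Lee and Oh \cite[Theorems 1.1, 1.3 and 1.7]{LO} proved that the convex core of a geometrically finite hyperbolic manifold of infinite volume contains only finitely many maximal totally geodesic submanifolds of dimension at least two, and that each of them is properly immersed. For convex cocompact three-manifolds this is due to McMullen, Mohammadi and Oh~\cite{MMO}. In our setting it says that
\begin{equation}\label{LOe}
\text{each compact subset of $\Hn$ meets the convex hulls of only finitely many $S\in\fS$.}
\end{equation}

\begin{lemma}\label{geo}
{\rm(a)} Each ball of radius $r$ contains the centers of $O(1)$ spheres $S\in\fS$ with $r\le\rad S<2r$.

{\rm(b)} For every $K\ge1$ there is a $\nu\in(0,1)$ with the following property. Let $x\in\Lambda$ and $0<r\le\nu$, and suppose that no $S\in\fS$ with $\rad S\ge Kr$ comes within distance $r$ of $x$. Then for each unit vector $\omega$ there is an $s\in[-r/\nu,r/\nu]$ with $B(x+s\omega,\nu r)\cap\Lambda=\emptyset$.
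\end{lemma}

\begin{proof}
The hull of a sphere with center $z$ contains the point $(z,\rad S)$ of the upper half-space. So the hulls of the spheres in (a) all meet one hyperbolic ball of fixed radius. They lie in the convex hull of $\Lambda$, on which $\Gamma$ acts cocompactly, and thus (a) follows from \eqref{LOe}.

Suppose that (b) fails for every $\nu=1/k$, with data $x_k$, $r_k$, $\omega_k$. The map $A_k(x)=(x-x_k)/r_k$ extends to an isometry sending $(x_k,r_k)$ to $(0,1)$. The point $(x_k,r_k)$ is at bounded distance from the geodesic joining $x_k$ to a farthest point of $\Lambda$, and hence from the orbit of $(0,1)$. So there are $\gamma_k\in\Gamma$ for which the isometries $g_k=A_k\gamma_k$ stay bounded. We may assume that $g_k\to g$ and $\omega_k\to\omega$.

For $|s|\le k$ the point $s\omega_k$ is within $1/k$ of $A_k\Lambda=g_k\Lambda$. Therefore the circle $\R\omega\cup\{\infty\}$ lies in $g\Lambda$, and so in $gS$ for some $S\in\fS$. The spheres $A_k(\gamma_kS)=g_kS$ converge to $gS$, which contains $0$ and $\infty$. For large $k$ they meet the unit ball and have radius greater than $K$. Since $\gamma_kS\in\fS$, this contradicts the hypothesis on $x_k$ and $r_k$.
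\end{proof}

\subsection{Reduction to estimates for the Fourier transform}

For $r>0$, let $\cF(r)$ be the set of $f\in L^2(\R^d)$ such that $\hat f$ is supported in $Y(1/r)$ for some copy $Y$ of $\Lambda$. This set is invariant under translations and modulations. For $Z\subset\R^d$ put
$$\cN_r(Z)=\sup\bigl\{\|f\|_{L^2(Z)}:\ f\in\cF(r),\ \|f\|_2=1\bigr\}.$$
If $T$ is a similarity of ratio $t$, then $\cN_{tr}(TZ)=\cN_r(Z)$. Also, for $t\ge1$,
\begin{equation}\label{scale}
\cF(r)\subset\cF(r/t)\qquad\text{and}\qquad\cN_{r/t}(Z)\lesssim t^{d/2}\cN_r(Z).
\end{equation}
The inequality holds because $Y(t/r)$ is covered by $O(t^d)$ translates of $Y(1/r)$, so that each $f\in\cF(r/t)$ is an orthogonal sum of $O(t^d)$ elements of $\cF(r)$.

We need one estimate near a sphere and one away from the large spheres. Let $w_{z,r}(x)=(1+|x-z|/r)^{-d-1}$.

\begin{proposition}\label{near}
There is a $b\in(0,1/2)$ such that, for every sphere $S$ with center $z$ and radius $r$,
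\begin{equation}\label{neare}
\int_{S(tr)}|f|^2\,dx\lesssim t^{2b}\int|f|^2w_{z,r}\,dx,\qquad f\in\cF(r),\quad0<t\le1 .
\end{equation}
In particular $\cN_r(S(tr))\lesssim t^b$ for all $t>0$.
\end{proposition}

\begin{proposition}\label{away}
There is a $b'>0$ such that, if $r'\le r\le1$ are powers of $2$ and
\begin{equation}\label{E}
E=\{x\in\Lambda:\ \dist(x,S)\ge r'\ \text{for all }S\in\fS\text{ with }\rad S\ge r\},
\end{equation}
then $\cN_r(E(tr'))\lesssim t^{b'}$ for all $t>0$, uniformly in $r$ and $r'$.
\end{proposition}

These are proved in \S3.3 and \S3.4. To bring them to bear on $\cB_h$ we linearize its phase, in the spirit of \cite[\S4]{BD}. Let $\Phi(x,y)=2\log|x-y|$ and
$$I_y(x)=\nabla_y\Phi(x,y)=2(y-x)/|x-y|^2 .$$
This is a M\"obius transformation in $x$, and with $e=(x-y)/|x-y|$ we have
\begin{equation}\label{inv}
|I_y(x)-I_y(x')|=\frac{2|x-x'|}{|x-y|\,|x'-y|},\qquad\partial_x\partial_y\Phi=-\frac{2}{|x-y|^2}\,({\rm Id}-2e\otimes e).
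\end{equation}
Fix $\chi$, and fix $c\in(0,1/100)$ so that $200c\le|x-y|\le1/(2c)$ on $\supp\chi$. We may assume that $h$ is small.

\begin{lemma}\label{lin}
Fix $\e\in(0,1)$. Let $h^{1-\e}\le\sigma\le r\le1$ and $\sigma^2\ge hr$. If $X\subset\R^d$ and $Y\subset\Lambda(h^{1-\e})$ is measurable, then
$$\|\one_{X(\sigma)}\cB_h\one_Y\|_{2\to2}\lesssim h^{-2d\e}\sup\,\cN_r\bigl(I_{y_0}(X(2\sigma)\cap B(x_0,cr))\bigr)+h,$$
where the supremum is over $y_0\in Y$ and $x_0$ with $100c\le|x_0-y_0|\le1/c$.
\end{lemma}

We first show how these three statements give the theorem.

\begin{proof}[Proof of Theorem~\ref{fup}]
Let $\theta=b/(4d)$ and $\rho=1-\e$, where $0<\e\le\theta/2$ will be chosen at the end. Let $r$ and $\delta$ be powers of $2$ with $r\approx h^{1-\theta}$ and $\delta\approx h^{\theta/5}$. For small $h$,
\begin{equation}\label{par}
h^\rho\le\delta^2r,\qquad h\le\delta^4r,\qquad r=o(\delta^2).
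\end{equation}
Define $E$ by \eqref{E} with $r'=\delta r$. Then
$$\Lambda(h^\rho)\subset E(\delta^2r)\ \cup\bigcup_{S\in\fS,\ \rad S\ge r}S(2\delta r).$$
We split the left cutoff in \eqref{fupe} accordingly. In (i) and (ii) we take $Y=\Lambda(h^\rho)$, and \eqref{par} guarantees the hypotheses of Lemma~\ref{lin}.

\smallskip
\noindent(i) \emph{The set $E$.}

Use Lemma~\ref{lin} with $X=E$ and $\sigma=\delta^2r$. By \eqref{inv}, the first order Taylor polynomial $T$ of $I_{y_0}$ at $x_0$ is a similarity of ratio $\approx1$. On $B(x_0,cr)$ it differs from $I_{y_0}$ by $O(r^2)=o(\sigma)$. So the set in the lemma lies in $T(E(3\sigma))$. By \eqref{scale} and Proposition~\ref{away}, the contribution is $O(h^{-2d\e}\delta^{b'}+h)$.

\smallskip
\noindent(ii) \emph{Spheres with $r\le\rad S<c$.}

For dyadic $\varrho\in[r,c]$, let $X$ be the union of the $S\in\fS$ with $\varrho\le\rad S<2\varrho$. Use Lemma~\ref{lin} with $\varrho$ in place of $r$ and $\sigma=2\delta\varrho$. By Lemma~\ref{geo}(a), only $O(1)$ of the sets $S(2\sigma)$ meet $B(x_0,c\varrho)$. Each of them lies in $B(x_0,10c)$, where $I_{y_0}$ is bi-Lipschitz. Its image is therefore within $O(\sigma)$ of $I_{y_0}(S)$, which is a sphere of radius $\approx\varrho$. By \eqref{scale} and Proposition~\ref{near}, the supremum in the lemma is $O(\delta^b)$. There are $O(\log(1/h))$ values of $\varrho$.

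\smallskip
\noindent(iii) \emph{Spheres with $\rad S\ge c$.}

There are finitely many of these. Fix one, and enlarge it to a sphere $S$ of dimension $d-1$. Note that $S(2\delta r)\subset S(h^{1-\theta})$. We now split the right cutoff as well.

For $Y=\Lambda(h^\rho)\setminus S(h^{2\theta})$, use Lemma~\ref{lin} with $X=S$, $\sigma=h^{1/2}$ and $1$ in place of $r$. Since $\dist(y_0,S)\ge h^{2\theta}$, the set $I_{y_0}(S)$ is a sphere whose radius $\varrho$ satisfies $1\lesssim\varrho\lesssim h^{-2\theta}$, by \eqref{inv}. The set in the lemma is within $O(\sigma)$ of it. By \eqref{scale} and Proposition~\ref{near}, the supremum is $O(h^{-d\theta}h^{b/2})=O(h^{b/4})$.

It remains to bound $\one_{S(h^{1-\theta})}\cB_h\one_{S(h^{2\theta})}$. For distinct $x,y\in S$ the reflection ${\rm Id}-2e\otimes e$ maps $T_yS$ onto $T_xS$. So, by \eqref{inv}, the restriction of $\Phi$ to $S\times S$ has nondegenerate mixed Hessian. On $\supp\chi$ this remains true, uniformly, for $S'\times S''$ when $S'$ and $S''$ are concentric with $S$ and close to it. By H\"ormander's $L^2$ bound for nondegenerate oscillatory integrals \cite{Ho73}, the kernel $e^{i\Phi/h}\chi$ defines an operator $L^2(S'')\to L^2(S')$ of norm $O(h^{(d-1)/2})$. The Cauchy--Schwarz inequality in the radial variables then gives
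$$\|\one_{S(h^{1-\theta})}\cB_h\one_{S(h^{2\theta})}\|_{2\to2}\lesssim h^{-1/2}(h^{1-\theta}h^{2\theta})^{1/2}=h^{\theta/2}.$$

\smallskip
Altogether, the left side of \eqref{fupe} is
$$O\bigl(h^{-2d\e}(\delta^{b'}+\delta^b\log(1/h)+h^{b/4})+h^{\theta/2}\bigr).$$
This is $O(h^{\beta_0})$ with $\beta_0>0$ if $\e$ is small. The choices of $\e$ and $\beta_0$ depend only on $b$, $b'$ and $d$, and so not on $\chi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lin}]
We start with an almost orthogonality statement. Let $h\le t\le1$ and tile $\R^d$ by cubes $Q$ of diameter $ch/(2t)$. Then, for all measurable $X'$ and $Y'$,
\begin{equation}\label{ao}
\|\one_{X'}\cB_h\one_{Y'}\|_{2\to2}\lesssim h^{-d\e/2}\sup_Q\|\one_{X'(t)}\cB_h\one_{Y'\cap Q}\|_{2\to2}+O(h^\infty).
\end{equation}
To see this, choose $\psi$ with $\one_{X'}\le\psi\le\one_{X'(t)}$ whose derivatives of order $k$ are $O(t^{-k})$. The kernel of $\cB_h^*\psi\cB_h$ is an integral in $x$ with phase $(\Phi(x,y')-\Phi(x,y))/h$. By \eqref{inv} and the symmetry of $\Phi$, the gradient of this phase has size $\approx|y-y'|/h$, and its higher derivatives are $O(|y-y'|/h)$. Each integration by parts gains $h/(t|y-y'|)$, so the kernel is $O(h^\infty)$ for $|y-y'|\ge h^{1-\e}/t$. Thus, when $\int\psi\,|\sum_Q\cB_h\one_{Y'\cap Q}f|^2$ is expanded, each cube interacts with only $O(h^{-d\e})$ others, up to a negligible error. The Cauchy--Schwarz inequality gives \eqref{ao}.

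Apply \eqref{ao} with $t=\sigma$. Then apply its analog for $\cB_h^*$ with $t=h/r$. With $s=h/\sigma\le h^\e$, and at the cost of a factor $h^{-d\e}$, we are left with operators $\one_{X'}\cB_h\one_{Y'}$ in which
$$X'\subset X(2\sigma)\cap B(x_0,cr),\qquad Y'\subset\Lambda(2h^{1-\e}/r)\cap B(y_0,2s),\qquad y_0\in Y .$$
If such an operator is nonzero, we can take $100c\le|x_0-y_0|\le1/c$.

Write $\Phi(x,y)=\Phi(x,y_0)+I_{y_0}(x)\cdot(y-y_0)+\Psi(x,y)$. The remainder $\Psi$ vanishes to second order at $y=y_0$. So, in the variables $(x-x_0)/r$ and $(y-y_0)/s$, the function $\Psi(x,y)-\Psi(x_0,y)$ and all its derivatives are $O(rs^2)$ on $B(x_0,2cr)\times B(y_0,4s)$. By hypothesis $rs^2\le h$. Hence $\chi(x,y)e^{i(\Psi(x,y)-\Psi(x_0,y))/h}$ is bounded in $C^\infty$ in these variables. After a smooth cutoff, we expand it in a Fourier series, whose coefficients are uniformly summable.

Unimodular functions of $x$ alone or of $y$ alone do not affect the norm. It therefore suffices to consider the kernel $h^{-d/2}e^{iI_{y_0}(x)\cdot(y-y_0)/h}$ on $X'\times Y'$. The substitutions $z=I_{y_0}(x)$, whose Jacobian is $\approx1$, and $\xi=(y-y_0)/h$ turn this operator into the inverse Fourier transform. The variable $\xi$ ranges over a subset of the $2h^{-\e}/r$-neighborhood of a copy of $\Lambda$. By \eqref{scale}, the norm is $O(h^{-d\e/2}\cN_r(I_{y_0}(X')))$.
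\end{proof}

\subsection{Estimates near a sphere}

We shall use the decay of spherical averages of Fourier transforms of measures. For $d\ge2$ and $d-\frac12<\alpha<d$ there is a $\tau>\alpha-1$ such that, for all $R\ge1$ and all positive measures $\m$ on the unit ball,
\begin{equation}\label{LR}
\int_{\mathbb S^{d-1}}|\hat\m(R\omega)|^2\,d\omega\lesssim R^{-\tau}\,\m(\R^d)\,\sup_{x,t}\,t^{-\alpha}\m(B(x,t)).
\end{equation}
This is due to Wolff~\cite{Wolff} for $d=2$ and to Luc\`a and Rogers~\cite{LRo} for $d\ge3$. Du and Zhang~\cite{DuZ} improved the exponent, but any $\tau>\alpha-1$ will do.

\begin{proof}[Proof of Proposition~\ref{near}]
By rescaling and enlarging $S$, we may assume that $S=\mathbb S^{d-1}$. Take $\psi\in\mathcal S(\R^d)$ with $|\psi|\ge1$ on $B(0,2)$ and with $\hat\psi$ supported in the unit ball. If $f\in\cF(1)$, then $\psi f\in\cF(1/2)$. So, by \eqref{scale}, it is enough to prove that $\cN_1(S(1/R))\lesssim R^{-b}$ for $R\ge2$.

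Let $Y$ be a copy of $\Lambda$ and let $Z=Y(1)\cap B(0,R)$. For measurable $W\subset Z$, apply \eqref{LR} to $d\m=R^{d-\alpha}\one_W(Rx)\,dx$. By \eqref{por} the supremum there is $O(1)$, and we obtain $\|\widehat{\one_W}\|_{L^2(S)}^2\lesssim R^{\alpha-\tau}|W|$. Thus, if $\|g\|_{L^2(S)}=1$ and $G=\widehat{g\,d\omega}$, then $|\int_WG|^2\lesssim R^{\alpha-\tau}|W|$. Taking for $W$ the subsets of $Z$ where $\pm\Re G$ or $\pm\Im G$ exceeds $s/2$, we find that
$$|\{\xi\in Z:|G(\xi)|>s\}|\lesssim R^{\alpha-\tau}s^{-2}.$$
Since $|G|\lesssim1$ and $|Z|\lesssim R^d$, it follows that $\int_Z|G|^2\lesssim1+R^{\alpha-\tau}\log R\lesssim R^{1-2b}$ for some $b\in(0,1/2)$. By duality, translation and modulation,
\begin{equation}\label{trace}
\sup_{x}\int_S|f(x+\omega)|^2\,d\omega\lesssim R^{1-2b}\|f\|_2^2
\end{equation}
whenever $f\in\cF(1)$ has its spectrum in a ball of radius $R$.

For a general $f\in\cF(1)$, write $f=\sum f_Q$ by restricting $\hat f$ to the cubes $Q$ of a tiling with diameter $R$. Choose $\phi\in\mathcal S(\R^d)$ with $\phi\ge\one_{B(0,2)}$ and $\hat\phi$ compactly supported, and let $\Theta(x)=R^{d-1}\int_S\phi(R(x-\omega))\,d\omega$. Then $\Theta\ge0$, $\Theta\gtrsim1$ on $S(1/R)$, and $\hat\Theta$ is supported in $B(0,CR)$. So, for each $Q$, the integral $\int f_Q\overline{f_{Q'}}\,\Theta$ vanishes for all but $O(1)$ cubes $Q'$. By \eqref{trace},
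\[
\int_{S(1/R)}|f|^2\lesssim\sum_Q\int|f_Q|^2\Theta\lesssim R^{-1}R^{1-2b}\sum_Q\|f_Q\|_2^2=R^{-2b}\|f\|_2^2 .\qedhere
\]
\end{proof}

\subsection{Estimates away from the large spheres}

Here we need the following unique continuation estimate, whose proof we defer to \S4. Given a measurable $U\subset\R^d$, call an integer $k\ge1$ \emph{$\nu$-porous} if for every unit vector $\omega$ there is an $s$ with $|s|\le2^k/\nu$ and $B(s\omega,\nu2^k)\subset U$.

\begin{lemma}\label{uc}
For $\nu,\eta\in(0,1)$ there are $J_0\in\mathbb N$ and $C$ with the following property. Suppose that, for every $J\le J_0$, at least half of the integers $1,\dots,J$ are $\nu$-porous for $U$. Then
$$\int_{B(0,2)}|f|^2\,dx\le\eta\int|f|^2w_{0,1}\,dx+C\int_U|f|^2\,dx,\qquad f\in\cF(1).$$
\end{lemma}

As in \cite{BD}, we shall show that mass is lost to the holes as the scale decreases. In our case this happens only on average over the scales.

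\begin{proof}[Proof of Proposition~\ref{away}]
We may assume that $E\ne\emptyset$. Let $r'=2^{-m}$, let $f\in\cF(r)$ have norm one, and put $d\m=|f|^2dx$. For $j\in\Z$ set
$$a_j=\m(E(2^{-j}))\le1,\qquad\tilde a_j=\sum_{k\ge0}2^{-k}a_{j-k}.$$
We must show that $a_j$ decays exponentially in $j-m$. Observe that if a family of points $z\in E(4\cdot2^{-j})$ has $O(1)$ members in each ball of radius $2^{-j}$, then
\begin{equation}\label{tails}
\sum_z\int w_{z,2^{-j}}\,d\m\lesssim\int(1+2^j\dist(x,E))^{-1}d\m(x)\lesssim\tilde a_j .
\end{equation}

Let $k_0\ge1$ be a large integer and $\eta>0$ a small number, both to be fixed in (iii). Until then the implicit constants do not depend on them. Let $\nu$ be given by Lemma~\ref{geo}(b) with $K=2^{k_0}$, and let $J_0$ be given by Lemma~\ref{uc} for $\nu/2$ and $\eta$. Choose an integer $J_1$ with $2^{J_0-J_1}\le\nu/4$, and put $j_*=m+J_1$.

\smallskip
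\noindent(i) \emph{Points close to a much larger sphere.}

For $i\ge m+2$, let $F_i$ be the set of $x\in E(2^{-i})$ which lie in $S(2^{1-i})$ for some $S\in\fS$ with $\rad S\ge2^{k_0-i}$. Any such $S$ comes within $3\cdot2^{-i}<r'$ of $E$. By \eqref{E} we must have $\rad S<r$, and therefore $f\in\cF(\rad S)$. Group these spheres according to the integer $k\ge k_0$ for which $2^{k-i}\le\rad S<2^{k+1-i}$. We apply \eqref{neare} to each sphere, and sum using Lemma~\ref{geo}(a) and \eqref{tails}. This gives
\begin{equation}\label{flat}
\m(F_i)\lesssim\sum_{k\ge k_0}2^{-2bk}\,\tilde a_{i-k},\qquad i\ge m+2 .
\end{equation}

\noindent(ii) \emph{Points with many porous scales.}

For $j\ge j_*$, let $G_j$ be the set of $x\in E(2^{-j})$ such that
\begin{equation}\label{good}
\#\{i:\ j-J\le i<j,\ x\in F_i\}\le J/2\quad\text{for all }J\le J_0 .
\end{equation}
The indices $i$ which occur here satisfy $i\ge m+2$ and $2^{-i}\le\nu$. Let $x\in G_j$, and pick $x'\in E$ with $|x-x'|\le2^{-j}$. If $j-J_0\le i<j$ and $x\notin F_i$, then Lemma~\ref{geo}(b) applies at the point $x'$ and the scale $2^{-i}$. When the radii of the resulting holes are halved, they lie in
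$$U_{x'}=B(x',2^{J_1-j})\setminus E(2^{-J_1-j}).$$
By \eqref{good}, we can thus apply Lemma~\ref{uc} to $f(x'+2^{-j}\,\cdot\,)$, which belongs to $\cF(2^jr)\subset\cF(1)$. We get
$$\m(B(x,2^{-j}))\le\eta\int w_{x',2^{-j}}\,d\m+C\,\m(U_{x'}).$$
Now sum over a maximal $2^{-j}$-separated set of points $x\in G_j$. The sets $U_{x'}$ lie in $E(2^{J_1-j})\setminus E(2^{-J_1-j})$ and have overlap $O(2^{dJ_1})$. By \eqref{tails},
\begin{equation}\label{gd}
\m(G_j)\lesssim\eta\,\tilde a_j+C_1(a_{j-J_1}-a_{j+J_1}),\qquad j\ge j_*,
\end{equation}
where $C_1$ depends only on $k_0$, $\eta$ and $\Gamma$.

\smallskip
\noindent(iii) \emph{Summation over the scales.}

Let $0<\kappa\le\min(b,1/J_0)$ and $p_j=2^{\kappa(j-j_*)}$. Put $A_L=\sum_{j\le L}p_ja_j$, which is finite, and fix $L\ge j_*$. We claim that
\begin{equation}\label{max}
\sum_{j_*\le j\le L}p_j\one_{E(2^{-j})\setminus G_j}(x)\le4\sum_{m+2\le i\le L}p_i\one_{F_i}(x).
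\end{equation}
Indeed, take the largest $j$ which contributes to the left side, and a $J\le J_0$ for which \eqref{good} fails. The indices in $(j-J,j]$ contribute at most $Jp_j$ to the left side. Those in $[j-J,j)$ contribute at least $4\cdot\frac J2\cdot\frac12p_j$ to the right side. Now repeat with the largest contributing index that is at most $j-J$. The intervals used on the right are disjoint, and \eqref{max} follows.

Integrate \eqref{max} against $\m$ and insert \eqref{flat} and \eqref{gd}. Since $\kappa\le b<1/2$, we have $\sum_{j\le L}p_j\tilde a_{j-k}\lesssim2^{bk}A_L$ for $k\ge0$. The differences $a_{j-J_1}-a_{j+J_1}$ are nonnegative, and
$$\sum_{j\le L}p_j(a_{j-J_1}-a_{j+J_1})=2^{\kappa J_1}A_{L-J_1}-2^{-\kappa J_1}A_{L+J_1}\le(2^{\kappa J_1}-2^{-\kappa J_1})A_L .$$
We arrive at
$$A_L\le\sum_{j<j_*}p_j+C_2\bigl(2^{-bk_0}+\eta+C_1(2^{\kappa J_1}-2^{-\kappa J_1})\bigr)A_L,$$
with $C_2$ depending only on $\Gamma$. First fix $k_0$ and $\eta$ so that $C_2(2^{-bk_0}+\eta)\le1/4$. This determines $J_0$, $J_1$ and $C_1$. Then fix $\kappa$ so small that the whole coefficient of $A_L$ on the right is at most $1/2$. It follows that $A_L\le2/(2^\kappa-1)$, and so $a_L\lesssim2^{-\kappa(L-m)}$ for $L\ge j_*$. For $L<j_*$ the same bound is trivial. This proves the proposition with $b'=\kappa/2$.
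\end{proof}

\section{Unique continuation estimates}

It remains to prove Lemma~\ref{uc}. We shall derive it by compactness from the following qualitative statement.

\begin{lemma}\label{holm}
Let $u\in\mathcal S'(\R^d)$, and suppose that $\hat u$ vanishes on a nonempty open set. Suppose also that there are $\nu\in(0,1)$ and $R_j\to\infty$ such that, for each $j$ and each unit vector $\omega$, $u$ vanishes on $B(sR_j\omega,\nu R_j)$ for some $s\in[-1,1]$. Then $u=0$.
\end{lemma}

For $d=1$ this is essentially a case of Beurling's gap theorem (see \cite[Chapter VII]{Koo}). In general it is a version, along a sequence of scales, of the microlocal form of Holmgren's theorem \cite[Theorem 8.5.6]{Ho}. The proof adapts the classical argument with Gaussian transforms and the maximum principle (see \cite{Sj}).

\begin{proof}
Suppose that $v=\hat u$ is not zero. Take a point outside $\supp v$ and a nearest point of $\supp v$. Modulating $u$ does not change its support, so we may assume that the latter point is $0$. Then, for some $a>0$ and some unit vector $\omega$,
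$$0\in\supp v\subset\{Q\ge0\},\qquad Q(\xi)=|\xi+a\omega|^2-a^2=|\xi|^2+2a\,\omega\cdot\xi .$$
Let $s_j$ be the numbers which the hypothesis provides for this $\omega$. After passing to a subsequence, $|s_j-s|\le\nu/4$ for all $j$ and some $s\in[-1,1]$. For $R=R_j\ge1$ consider the entire function
$$F_R(z)=\bigl\langle v,\,e^{R(iz\cdot\xi-|\xi|^2/2)}\bigr\rangle=(2\pi/R)^{d/2}\bigl\langle u,\,e^{-(y-Rz)^2/(2R)}\bigr\rangle,\qquad z\in\mathbb C^d .$$
Since $v$ is tempered, there are $C$ and $N$ with
\begin{equation}\label{f1}
|F_R(z)|\le CR^N(1+|z|)^Ne^{R|\Im z|^2/2}.
\end{equation}

Fix $x\in\R^d$ with $|x|\le\nu/4$, and let $z=x+\zeta\omega$, where $|\Re\zeta|\le2$ and $|\Im\zeta|\le a/2$. We can improve \eqref{f1} in two situations. First let $t=\Im\zeta\ge0$. In the first formula for $F_R$ we may insert a factor $\vartheta(RQ(\xi))$, where $\vartheta$ is smooth, equals one near $[0,\infty)$ and vanishes on $(-\infty,-1]$. On the support of this factor the real part of the exponent is
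$$-\tfrac t{2a}RQ(\xi)-R\bigl(\tfrac12-\tfrac t{2a}\bigr)|\xi|^2\le\tfrac14-\tfrac14R|\xi|^2 .$$
Hence $F_R(z)$ is bounded by a power of $R$. Next let $\zeta$ lie in the real segment $\Sigma=[s-\nu/4,s+\nu/4]$. Then $u$ vanishes on $B(Rz,\nu R/4)$, and the second formula shows that $F_R(z)=O(e^{-c_0R})$ for some $c_0>0$.

So, if $C_0$ and $N_0$ are large, the subharmonic function
$$\psi(\zeta)=R^{-1}\log\bigl(|F_R(x+\zeta\omega)|/(C_0R^{N_0})\bigr)$$
is at most $(\Im\zeta)^2/2$ on our rectangle, at most $0$ on its upper half, and at most $-c_0$ on $\Sigma$. Let $H$ be the harmonic measure of $\Sigma$ in the upper half of the rectangle. The maximum principle gives $\psi\le-c_0H$ there. Since $H$ is positive, Harnack's inequality in discs tangent to the real axis shows that $H(\zeta)\ge c_1\Im\zeta$ near $0$, with $c_1>0$. Averaging $\psi$ over a small circle $|\zeta|=\varrho$, we obtain
$$\psi(0)\le-c_0c_1\varrho/\pi+\varrho^2/2 .$$
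The right side is negative for a small $\varrho$ which is independent of $x$ and $R$. Thus $F_R(x)$ is exponentially small, uniformly for real $|x|\le\nu/4$.

We combine this with \eqref{f1} for real $|x|>\nu/4$. For some $c_2>0$, and uniformly in $\xi_0\in\R^d$,
$$e^{-R|\xi_0|^2}\bigl\langle v,\,e^{-R|\xi-\xi_0|^2}\bigr\rangle=\Bigl(\frac R{2\pi}\Bigr)^{d/2}\int F_R(x)\,e^{-2iRx\cdot\xi_0-R|x|^2/2}\,dx=O(e^{-c_2R}).$$
The convolutions of $v$ with $(R/\pi)^{d/2}e^{-R|\xi|^2}$ therefore tend to zero uniformly on $\{|\xi_0|^2\le c_2/2\}$ as $R=R_j\to\infty$. They also tend to $v$ as distributions. This contradicts $0\in\supp v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{uc}]
Fix $\phi\in C_0^\infty(\R^d)$ equal to one on $B(0,2)$, and let $w(x)=(1+|x|^2)^{-(d+1)/4}$, so that $w^2\approx w_{0,1}$. We claim that for every $\eta'>0$ there is a $J_0$ such that, under the hypothesis of the lemma,
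\begin{equation}\label{weak}
\Bigl|\int f\phi\,dx\Bigr|^2\le\eta'\|wf\|^2_{H^{-d}}+J_0\|\one_Uf\|^2_{H^{-d}},\qquad f\in\cF(1).
\end{equation}
Granting this, we apply it to $e^{-ix\cdot\xi}f\in\cF(1)$ and integrate over $\xi\in\R^d$. By Plancherel's theorem the left side becomes $(2\pi)^d\|\phi f\|_2^2$. On the right we use the identity $\int\|e^{-ix\cdot\xi}g\|^2_{H^{-d}}\,d\xi=C_d\|g\|_2^2$. The lemma follows if $\eta'$ is a small multiple of $\eta$.

Suppose that the claim is false. Then for each $l$ there are $U_l$ and $f_l\in\cF(1)$ which satisfy the hypothesis and violate \eqref{weak} with $J_0=l$. Normalize $\|wf_l\|_{H^{-d}}=1$. The numbers $\int f_l\phi$ are then bounded, so $\one_{U_l}f_l\to0$ in $H^{-d}$. After passing to a subsequence, $wf_l$ converges weakly in $H^{-d}$, and hence $f_l$ converges in $\mathcal S'$ to some $u$. We have $|\langle u,\phi\rangle|^2\ge\eta'$, so $u\ne0$.

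By \eqref{por}, each $\hat f_l$ vanishes on a unit ball contained in $B(0,2/\nu_0)$. The centers of these balls have a limit point, and $\hat u$ vanishes near it.

By a diagonal argument we may assume that each integer $k$ is either $\nu$-porous for $U_l$ for all large $l$, or for no large $l$. For every $J$, at least half of $1,\dots,J$ are of the first kind, so there are infinitely many such $k$. Fix one, and fix a unit vector $\omega$. For large $l$ we have $B(s_l\omega,\nu2^k)\subset U_l$ with $|s_l|\le2^k/\nu$. If $s$ is a limit point of the $s_l$, then $u$ vanishes on $B(s\omega,\nu2^k)$, because $\one_{U_l}f_l\to0$. Thus $u$ satisfies the hypotheses of Lemma~\ref{holm}, with the radii $2^k/\nu$ and with $\nu^2$ in place of $\nu$. Hence $u=0$, which is a contradiction.
\end{proof}

\end{document}
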